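\documentclass[12pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\bias}{bias}
\newcommand{\REF}{\textnormal{REF}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\lin}{\mathrm{in}}
\newcommand{\lout}{\mathrm{out}}
\newcommand{\cl}[1]{\langle #1\rangle}

\title{The Proof Analysis Problem for Cutting Planes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The formula $\REF(F,s)$ of Atserias and M\"uller says that a CNF $F$ has a resolution refutation of length $s$, so to refute it is to prove a resolution lower bound. We prove three results for all $s$ above a fixed polynomial in the size of $F$. (1) If $F$ is unsatisfiable, then every refutation of $\REF(F,s)$ in Cutting Planes or in Stabbing Planes, with arbitrary coefficients, has length $2^{s^{\Omega(1)}}$. (2) If $F$ is satisfiable, then a satisfying assignment can be computed in deterministic polynomial time from any Cutting Planes refutation of $\REF(F,s)$. (3) Both proof systems are analyzable in the sense of Arteche, Atserias, de Rezende and Khaniki, who proved this for Resolution and left it open for stronger systems.
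\end{abstract}

\section{Introduction}
Which proof systems can prove lower bounds for Resolution? The question is made precise by the \emph{refutation statement} $\REF(F,s)$, a CNF whose satisfying assignments describe the resolution refutations of $F$ with $s$ lines. This formula is easy to refute when $F$ is satisfiable: one fixes a satisfying assignment and shows, line by line, that it satisfies every clause of the alleged refutation. Pudl\'ak \cite{Pudlak} observed that Resolution can carry out this argument in polynomial size. Atserias and M\"uller \cite{AM} proved that Resolution has no short argument when $F$ is unsatisfiable, and deduced that automating Resolution is NP-hard. Their lower bound is for a \emph{relativized} statement, in which lines can be switched off. Garl\'{\i}k \cite{Garlik} proved the lower bound for $\REF(F,s)$ itself.

Arteche, Atserias, de Rezende and Khaniki \cite{PAP} turned this into an algorithmic question. The \emph{Proof Analysis Problem} for a proof system $P$ asks, given $F$ and a $P$-refutation of the refutation statement for $F$ and $s$, whether $F$ is satisfiable. The system is \emph{analyzable} if the problem can be solved in polynomial time once $s$ exceeds a suitable polynomial in the size of $F$. They showed that Resolution is analyzable, and that a satisfying assignment can even be extracted from the refutation in polynomial time, while the problem is NP-complete for Extended Frege. Arteche, de Rezende, Khaniki and Risse \cite{PAPFrege} then showed that it is NP-hard under quasipolynomial-time reductions for every system that p-simulates depth-2 Frege. For $k$-DNF Resolution, lower bounds for refutation statements are derived in \cite{WPHP} from a hypothesis on the weak pigeonhole principle.

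It was left open in \cite{PAP} whether the stronger systems to which the Atserias--M\"uller theorem has been extended are analyzable. We settle this for Cutting Planes. There are two reasons why earlier work does not decide this case. First, the hardness of refutation statements comes from a pigeonhole principle \cite{AM,dRGNPRS}, and Cutting Planes has short proofs of the pigeonhole principle \cite{CCT}. Second, the proof by G\"o\"os, Koroth, Mertz and Pitassi \cite{GKMP} that automating Cutting Planes is NP-hard concerns a different formula, obtained by composing a refutation statement with a gadget.

\subsection{Results in This Paper}
Throughout, $F$ is a CNF with $r$ clauses in $n$ variables. We say that $s$ is \emph{large for} $F$ if $s\geq \max\{s_0,(2n^2r)^{62}\}$, where $s_0$ is a sufficiently large absolute constant. We have not tried to optimize the exponents.

The first result is a lower bound. It holds for semantic Cutting Planes, which allows every sound inference with two premises, and for Stabbing Planes \cite{SP}, which models branch-and-cut algorithms. Coefficients are unrestricted in both.

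\begin{theorem}\label{thm:lower}
Let $F$ be unsatisfiable and let $s$ be large for $F$. Then every semantic Cutting Planes refutation of $\REF(F,s)$ has length greater than $2^{s^{1/63}}$, and every Stabbing Planes refutation of $\REF(F,s)$ has length greater than $2^{s^{1/125}}$.
\end{theorem}

Thus neither system has short proofs of any superpolynomial resolution lower bound for unsatisfiable formulas. Our main result is that a Cutting Planes refutation of $\REF(F,s)$ gives away a satisfying assignment whenever one exists.

\begin{theorem}\label{thm:extract}
There is a deterministic algorithm that, given $F$, an integer $s$ large for $F$, and a semantic Cutting Planes refutation $\Pi$ of $\REF(F,s)$, outputs a satisfying assignment of $F$ or correctly reports that there is none. It runs in time polynomial in $s$ and the size of $\Pi$. In particular, Cutting Planes is analyzable.
\end{theorem}

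\begin{theorem}\label{thm:SP}
Given $F$, an integer $s$ large for $F$, and a Stabbing Planes refutation $\Pi$ of $\REF(F,s)$, satisfiability of $F$ can be decided in time polynomial in $s$ and the size of $\Pi$. In particular, Stabbing Planes is analyzable. A satisfying assignment, if one exists, can be found in quasipolynomial time.
\end{theorem}

The theorems carry over to the relativized statement (Remark \ref{rem:encodings}).

The proofs have two ingredients. The first is that $\REF(F,s)$ needs no gadget, because its own premise pointers can serve as one. We split the lines into many copies of a few blocks. The pointers select one copy of each block, and every line of an unselected copy is turned into a weakening of a fixed clause of $F$, which makes its remaining content irrelevant.

The second is a lifting theorem whose proof is an efficient algorithm. The setting, with one party for the selector and one party for each field of a block, is that of \cite{GKMP}. The removal of small error sets for each proof line goes back to Garg, G\"o\"os, Kamath and Sokolov \cite{GGKS}, and we use density restoration and bias estimates in the manner of G\"o\"os, Pitassi and Watson \cite{GPW}. These arguments manipulate sets of exponential size. We show that one can work instead inside sample spaces of bounded independence whose size is polynomial in the length of the Cutting Planes refutation and of the formula.

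\subsection{Outline of the Paper}
Section \ref{sec:prelim} defines the proof systems and the formula $\REF(F,s)$.

Section \ref{sec:nested} introduces nested refutations, a common format for the two proof systems.

Section \ref{sec:lifting} proves the lifting theorem for nested refutations.

Section \ref{sec:embedding} shows that $\REF(F,s)$ satisfies its hypotheses.

Section \ref{sec:main} derives Theorems \ref{thm:lower}, \ref{thm:extract} and \ref{thm:SP}.

\section{Preliminaries}\label{sec:prelim}
We put $[n]=\{1,\ldots,n\}$, and logarithms are binary unless a base is shown. For a variable $x$ we write $x^1=x$ and $x^0=\neg x$. Clauses are sets of literals. The formula $F$ has variables $x_1,\ldots,x_n$ and non-tautological clauses $C_1,\ldots,C_r$. For a binary string $\sigma$ of length $i\leq n$, let
\[ \cl{\sigma}=\{x_j^{1-\sigma_j}: j\in[i]\}. \]
This is the clause falsified by exactly those assignments that begin with $\sigma$. We identify a clause with the linear inequality saying that the sum of its literals is at least $1$.

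A \emph{semantic Cutting Planes refutation} of a CNF $\Phi$ is a sequence of linear inequalities with integer coefficients, the last of which has no $0/1$ solution. Each inequality is a clause of $\Phi$ or follows, over $0/1$ assignments, from at most two indicated earlier inequalities. Ordinary Cutting Planes refutations are of this form. The \emph{length} is the number of inequalities.

A \emph{Stabbing Planes refutation} of a CNF $\Phi$ in variables $z$ is a binary tree in which the two edges below each inner node carry inequalities $c\cdot z\leq c_0$ and $c\cdot z\geq c_0+1$, for an integer vector $c$ and an integer $c_0$. For every leaf, the inequalities on the path to it, the clauses of $\Phi$ and the bounds $0\leq z_i\leq 1$ must have no common real solution. The \emph{length} is the number of nodes. In both systems, \emph{size} means the number of bits.

We use the formula $\REF(F,s)$ of \cite{AM}. For each line $u\in[s]$, the variable $D[u,i,e]$, with $i\in[n]$ and $e\in\{0,1\}$, says that $x_i^e$ belongs to line $u$. The variables $V[u,i]$, $0\leq i\leq n$, give the pivot of the line. The variables $I[u,j]$, $0\leq j\leq r$, give the clause of $F$ that it weakens. The variables $L[u,v]$ and $R[u,v]$, $0\leq v\leq s$, are its left and right premise pointers. The value $0$ means `none'. The formula has the usual clauses saying that, for each $u$, exactly one variable is true in each of the groups $V[u,\cdot]$, $I[u,\cdot]$, $L[u,\cdot]$, $R[u,\cdot]$. Its other clauses are as follows, where $u,v\in[s]$, $i,i'\in[n]$, $j\in[r]$ and $e\in\{0,1\}$:
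\begin{align}
& I[u,0]\lor V[u,0], \qquad \neg I[u,0]\lor\neg V[u,0], \label{c:first}\\
& \neg I[u,0]\lor\neg L[u,0], \qquad \neg I[u,0]\lor\neg R[u,0],\\
& \neg L[u,v],\qquad \neg R[u,v] && \text{for } v\geq u,\\
& \neg D[u,i,0]\lor\neg D[u,i,1],\qquad \neg D[s,i,e], \label{c:lastform}\\
& \neg I[u,j]\lor D[u,i,e] && \text{for } x_i^e\in C_j, \label{c:ax}\\
& \neg L[u,v]\lor\neg V[u,i]\lor D[v,i,1],\\
& \neg R[u,v]\lor\neg V[u,i]\lor D[v,i,0],\\
& \neg L[u,v]\lor\neg V[u,i]\lor\neg D[v,i',e]\lor D[u,i',e] && \text{for } i'\neq i,\\
& \neg R[u,v]\lor\neg V[u,i]\lor\neg D[v,i',e]\lor D[u,i',e] && \text{for } i'\neq i. \label{c:last}
\end{align}

We specify assignments to these variables by describing the lines. Each line gets a non-tautological clause, which is empty for line $s$. Each line is either \emph{initial}, with a label $j\in[r]$, or \emph{derived}, with a pivot $x_i$. A derived line has two pointers to earlier lines. An initial line may have such pointers too, and they then play no role. Any such description satisfies the exactly-one clauses and \eqref{c:first}--\eqref{c:lastform}.

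An initial line with label $j$ is \emph{correct} if it contains $C_j$. A derived line with pivot $x_i$ is \emph{correct} if its left premise contains $x_i$, its right premise contains $\neg x_i$, and it contains every literal of either premise on a variable other than $x_i$. If line $u$ is correct, then the clauses \eqref{c:ax}--\eqref{c:last} with this $u$ are satisfied.

Finally, we need Bonami's inequality \cite[Theorem 9.21]{OD}: if $f$ is a real multilinear polynomial of degree at most $k$ in independent uniform $\pm1$ variables and $p\geq1$, then
\begin{equation}\label{eq:bonami}
\E[f^{2p}]^{1/(2p)}\leq (2p-1)^{k/2}\,\E[f^2]^{1/2}.
\end{equation}

\section{Nested Refutations}\label{sec:nested}
In a nested refutation, an inequality is proved by assuming that it fails, proving a sequence of lemmas under this assumption, and reaching a contradiction.

\begin{definition}\label{def:nested}
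Consider a finite rooted tree in which the children of each node are linearly ordered and each non-root node $v$ carries a linear inequality $I_v$ with rational coefficients in the variables of a CNF $\Phi$. The \emph{region} of a node $v$ is the set of $0/1$ assignments that violate $I_u$ for every non-root node $u$ on the path from the root to $v$, including $v$. A node is \emph{available} at $v$ if it is a child of $v$, an earlier sibling of $v$, or an earlier sibling of an ancestor of $v$.

The tree is a \emph{nested refutation} of $\Phi$ if every node $v$, including the root, has at most two indicated \emph{premises} such that every assignment in the region of $v$ violates one of them. A premise is a clause of $\Phi$ or the inequality $I_u$ of a node $u$ available at $v$. The \emph{depth} of a node is its distance from the root, and the depth of the refutation is the largest depth of a node.
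\end{definition}

A node available at $v$ comes before $v$ in the postorder traversal of the tree.

The second part of the next proposition uses recursion on the smaller subtree, as do the arguments of \cite{FGIPRTW} and \cite{GP}.

\begin{proposition}\label{prop:nested}
Let $\Phi$ have $N$ clauses.
\begin{enumerate}[(i)]
\item A semantic Cutting Planes refutation of $\Phi$ of length $S$ yields a nested refutation of depth $1$ with $S+1$ nodes.
\item A Stabbing Planes refutation of $\Phi$ of length $S$ yields a nested refutation of depth at most $\log S+1$ with at most $S(S+N+1)$ nodes.
\end{enumerate}
Both translations take polynomial time.
\end{proposition}

\begin{proof}
For (i), make the lines the children of the root, in their given order. A line that is a clause has this clause as its premise, the other lines keep their premises, and the premise of the root is the last line.

For (ii), we define a procedure $\mathrm{Build}(v,w)$, where $v$ is a new node of the nested refutation and $w$ is a node of the Stabbing Planes tree. It is first called on the two roots. It maintains that each inequality on the path to $w$ either holds throughout the region of $v$ or is $I_u$ for an existing node $u$ available at $v$.

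While $w$ is an inner node, do the following. Let $w'$ and $w''$ be its children, with the subtree of $w'$ no larger than that of $w''$, and let $E'$ and $E''$ be the inequalities on the edges to them. Give $v$ a new last child $u$ with $I_u=E''$. A $0/1$ assignment that violates $E''$ satisfies $E'$, so $E'$ holds throughout the region of $u$. Call $\mathrm{Build}(u,w')$, and then replace $w$ by $w''$.

When $w$ is a leaf, Farkas' lemma gives a nonnegative combination of the path inequalities, the clauses and the bounds that reads $0\geq1$. It can be found by linear programming. Let $E_1,\ldots,E_k$ be the clauses together with the path inequalities of the form $I_u$ with $u$ available at $v$, and let $\mu_1,\ldots,\mu_k$ be their multipliers. Give $v$ new last children $u_1,\ldots,u_k$ with $I_{u_j}=\sum_{i\leq j}\mu_iE_i$. The premises of $u_j$ are $E_j$ and, if $j>1$, $I_{u_{j-1}}$. All other inequalities in the combination hold throughout the region of $v$. Hence $I_{u_k}$ is violated throughout this region, and we make it the premise of $v$.

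Each recursive call at least halves the subtree, which gives the bound on the depth. One node is created for the root and for each inner node, and at most $S+N$ for each leaf.
\end{proof}

\section{An Algorithmic Lifting Theorem}\label{sec:lifting}
Fix a set $\mathcal B$ of $B\geq1$ \emph{blocks} and positive integers $q,m,d$. We think of each block as having $q$ copies, and of each copy as storing a \emph{record}, that is, a tuple of $m$ \emph{fields} of $d$ bits each.

A \emph{selector} is a vector $a\in[q]^{\mathcal B}$. A \emph{partial selector} is a partial function $\alpha$ from $\mathcal B$ to $[q]$, and $|\alpha|$ is the size of its domain. A \emph{table} is an array $y=(y_{b,i})_{b\in\mathcal B,i\in[q]}$ of $d$-bit strings. A \emph{point} is a tuple $(a,y^1,\ldots,y^m)$ consisting of a selector and one table for each field. A \emph{position} is a partial function $\gamma$ from blocks to records. The point \emph{realizes} $\gamma$ if
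\[ \gamma(b)=(y^1_{b,a_b},\ldots,y^m_{b,a_b})\qquad\text{for all } b\in\dom(\gamma). \]

\begin{definition}\label{def:presentation}
A \emph{presentation} of a CNF $\Phi$ consists of a map $z$ from points to assignments to the variables of $\Phi$, a family of positions called \emph{legal}, and a set $\supp(C)$ of at most two blocks for each clause $C$ of $\Phi$, subject to the following conditions.
\begin{enumerate}[(P1)]
\item\label{P:owner} The value that $z$ gives to any one variable depends on only one of the $m+1$ components of the point.
\item\label{P:closed} The empty position is legal, and every restriction of a legal position is legal.
\item\label{P:sound} If a point realizes a legal position whose domain includes $\supp(C)$, then its image under $z$ satisfies $C$.
\end{enumerate}
The presentation is \emph{explicit} if the component on which a variable depends, the value of the variable, and the sets $\supp(C)$ can be computed in time polynomial in $q$.

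A \emph{request} consists of a legal position $\gamma$ and a set of blocks $J\supseteq\dom(\gamma)$. Its \emph{size} is $|J|$. An \emph{answer} to it is a legal position with domain $J$ that extends $\gamma$.
\end{definition}

\begin{theorem}\label{thm:lifting}
Let $\Phi$ have an explicit presentation with $q=\kappa^2$, where $\kappa$ is a power of two and
\begin{equation}\label{eq:kappa}
\kappa\geq(40\,mB^22^d)^4.
\end{equation}
Let $\Pi$ be a nested refutation of $\Phi$ with $M$ nodes and depth at most $h$, where $h\geq1$ is an integer. Let $W\geq2$ be an integer such that
\begin{equation}\label{eq:W}
(2M)^h\leq\kappa^W\qquad\text{and}\qquad hW\leq B^2.
\end{equation}
Then there is a deterministic procedure that issues requests of size at most $3W$ one at a time, and that, whichever answers it is given, receives fewer than $M$ answers before one of its requests is left unanswered. Its running time is polynomial in $q^{hW}$ and the size of $\Pi$.
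\end{theorem}

We prove the theorem in the remainder of the section. We say that a point violates an inequality, or lies in a region, if its image under $z$ does.

We first fix two sample spaces. Identify $[q]$ with $\mathbb F_q$. Let $\mathcal A$ consist of the selectors obtained by evaluating the polynomials of degree less than $3W$ over $\mathbb F_q$ at $B$ fixed distinct elements. Let $\mathcal Y$ consist of the tables obtained by evaluating the polynomials of degree less than $24hW$ over $\mathbb F_{q^2}$ at $Bq$ fixed distinct elements and keeping $d$ bits of each value. Different polynomials count as different members. Any $3W$ entries of a random member of $\mathcal A$ are independent and uniform, and so are any $24hW$ entries of a random member of $\mathcal Y$. Both spaces have size $q^{O(hW)}$, and the procedure stores their subsets as lists. Probabilities over such subsets are always uniform.

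\begin{definition}
Let $\alpha$ be a partial selector and $c\geq 1$. A nonempty set $A\subseteq\mathcal A$ is \emph{$c$-spread with core $\alpha$} if every member of $A$ extends $\alpha$ and
\[ \Pr_{a\in A}[a\supseteq\beta]\leq c\,\kappa^{-|\beta|} \]
for every partial selector $\beta$ with $1\leq|\beta|\leq2W$ and $\dom(\beta)\cap\dom(\alpha)=\emptyset$.
\end{definition}

\begin{lemma}\label{lem:range}
Let $A$ be $2$-spread with core $\alpha$, and let $Y_1,\ldots,Y_m\subseteq\mathcal Y$ each have size at least $\kappa^{-5hW}|\mathcal Y|$. Then some $a\in A$ has the following property. For every $\ell\in[m]$ and every set $J$ of at most $2W$ blocks outside $\dom(\alpha)$, the tuple $(y_{b,a_b})_{b\in J}$ takes all $2^{d|J|}$ values as $y$ ranges over $Y_\ell$.
\end{lemma}

\begin{proof}
Put $\Lambda=5hW\leq5B^2$. Let $K$ be a set of $k$ blocks outside $\dom(\alpha)$, with $1\leq k\leq2W$, and let $\xi=(\xi_b)_{b\in K}$ be nonzero vectors in $\mathbb F_2^d$. For $\beta\in[q]^K$ define
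\[ \chi_\beta(y)=\prod_{b\in K}(-1)^{\xi_b\cdot y_{b,\beta(b)}},\qquad \bias_\ell(K,\xi,\beta)=\E_{y\in Y_\ell}[\chi_\beta(y)]. \]
Fix $\ell$, $K$ and $\xi$. Let $\epsilon_\beta\in\{-1,1\}$ be the sign of $\bias_\ell(K,\xi,\beta)$, and let
\[ f=\sum_{\beta\in[q]^K}\Pr_{a\in A}[a\supseteq\beta]\;\epsilon_\beta\chi_\beta . \]
Then $\E_{y\in Y_\ell}[f]=\E_{a\in A}\bigl|\bias_\ell(K,\xi,a|_K)\bigr|$.

For a fully random table, the signs $(-1)^{\xi_b\cdot y_{b,i}}$ are independent and uniform, and $f$ is multilinear of degree $k$ in them. Its second moment is $\sum_\beta\Pr[a\supseteq\beta]^2\leq2\kappa^{-k}$. Let $p=\lceil2\Lambda/k\rceil$, so that $p\leq2\Lambda$. Each monomial of $f^{2p}$ involves at most $2pk\leq4\Lambda+2k\leq24hW$ entries of the table. Hence $f^{2p}$ has the same mean on $\mathcal Y$ as on a fully random table. By \eqref{eq:bonami},
\begin{align*}
\E_{y\in Y_\ell}[f]&\leq\bigl(\kappa^{\Lambda}\,\E_{y\in\mathcal Y}[f^{2p}]\bigr)^{1/(2p)}\\
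&\leq\kappa^{k/4}\,(4\Lambda)^{k/2}\sqrt2\,\kappa^{-k/2}\leq\bigl(7B\kappa^{-1/4}\bigr)^k.
\end{align*}
There are at most $(B2^d)^k$ pairs $(K,\xi)$ with $|K|=k$. So \eqref{eq:kappa} gives
\[ \E_{a\in A}\sum_{\ell,K,\xi}\bigl|\bias_\ell(K,\xi,a|_K)\bigr|\leq m\sum_{k\geq1}\Bigl(\frac{7}{40m}\Bigr)^k<1. \]
Choose $a\in A$ for which the sum is less than $1$. By Fourier inversion, each value of $(y_{b,a_b})_{b\in J}$ has probability at least
\[ 2^{-d|J|}\Bigl(1-\sum_{\emptyset\neq K\subseteq J}\ \sum_\xi\bigl|\bias_\ell(K,\xi,a|_K)\bigr|\Bigr)>0 \]
for $y\in Y_\ell$.
\end{proof}

\begin{definition}\label{def:box}
A \emph{box} for a node $v$ of depth $j$ is a set of points $A\times Y_1\times\cdots\times Y_m\subseteq\mathcal A\times\mathcal Y^m$, together with a partial selector $\alpha$ and a legal position $\gamma$ having the same domain, such that:
\begin{enumerate}[(B1)]
\item\label{B:spread} $|\alpha|\leq W$, the set $A$ is $1$-spread with core $\alpha$, and $|A|\geq(2M)^{-j}\kappa^{-|\alpha|}|\mathcal A|$;
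\item\label{B:dense} $|Y_\ell|\geq\eta^j|\mathcal Y|$ for every $\ell$, where $\eta=1/(2M\kappa^{3W})$;
\item\label{B:region} every point of the box realizes $\gamma$ and lies in the region of $v$.
\end{enumerate}
\end{definition}

The next lemma discards a small part of a box, so that a single suitable point in the region of a child can be enlarged to a box for that child.

\begin{lemma}\label{lem:clean}
Let $A\times Y_1\times\cdots\times Y_m$ be a box for a node $v$ with children $u_1,\ldots,u_c$, in this order. There are sets $Q^i=A^i\times Y^i_1\times\cdots\times Y^i_m$, with $Q^0$ the given box and $Q^0\supseteq Q^1\supseteq\cdots\supseteq Q^c$, and partial selectors $\alpha_i(a)\subseteq a$ of size at most $W$ for $i\in[c]$ and $a\in A^i$, such that the following hold.
\begin{enumerate}[(i)]
\item\label{clean:half} $|A^c|\geq|A|/2$, and $|Y^c_\ell|\geq|Y_\ell|/2$ for every $\ell$.
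\item\label{clean:box} If a point $(a,y^1,\ldots,y^m)\in Q^i$ violates $I_{u_i}$ and realizes a legal position with domain $\dom(\alpha_i(a))$, then $Q^{i-1}$ includes a box for $u_i$.
\end{enumerate}
The factors of the sets $Q^i$, the partial selectors, and the box in \ref{clean:box} can be computed in time polynomial in $q^{hW}$ and the size of $\Pi$.
\end{lemma}

\begin{proof}
Let $\alpha$ be the core of the box and $j$ the depth of $v$. There is nothing to prove if $c=0$, so assume $c\geq1$, and hence $j+1\leq h$. We construct $Q^i$ from $Q^{i-1}$. By \ref{P:owner}, there are efficiently computable functions $H,G_1,\ldots,G_m$ such that a point violates $I_{u_i}$ if and only if
\begin{equation}\label{eq:separable}
H(a)+G_1(y^1)+\cdots+G_m(y^m)<0.
\end{equation}

\emph{Selectors.} Start with $P=A^{i-1}$, and repeat the following while $|P|\geq|A|/(2M)$. Among the partial selectors $\alpha'\supseteq\alpha$ of size at most $3W$ that satisfy
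\[ \Pr_{a\in P}[a\supseteq\alpha']\geq\kappa^{|\alpha|-|\alpha'|}, \]
take one of the largest size. There is one, since $\alpha$ qualifies. Let $P'=\{a\in P:a\supseteq\alpha'\}$ and let $a\in P'$ maximize $H$. Put $\alpha_i(a)=\alpha'$ and $A_i(a)=P'$, and remove the single member $a$ from $P$. When the loop ends, let $A^i$ be the set of members that were removed from $P$. Then $|A^{i-1}\setminus A^i|<|A|/(2M)$.

We check that each pair $\alpha',P'$ satisfies \ref{B:spread} at depth $j+1$. By $3W$-wise independence and the choice of $\alpha'$,
\[ \kappa^{-2|\alpha'|}\geq\frac{|P'|}{|\mathcal A|}\geq\kappa^{|\alpha|-|\alpha'|}\,\frac{|A|}{2M|\mathcal A|}\geq(2M)^{-(j+1)}\kappa^{-|\alpha'|}. \]
This gives the required size of $P'$. It also gives $\kappa^{|\alpha'|}\leq(2M)^h$, so $|\alpha'|\leq W$ by \eqref{eq:W}. If some $\beta$ contradicted the $1$-spreadness of $P'$, then $\alpha'\cup\beta$ would be a larger qualifying partial selector of size at most $3W$. So $P'$ is $1$-spread with core $\alpha'$.

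\emph{Tables.} Fix $\ell$ and put $N_\ell=\lceil\eta|Y_\ell|\rceil$. A \emph{pattern} is a partial selector $\alpha'$ of size at most $W$ together with a $d$-bit string for each block of its domain. A table \emph{matches} the pattern if it has these strings at the entries $(b,\alpha'(b))$. There are at most $(Bq2^d+1)^W\leq\kappa^{3W}$ patterns.

For each pattern, list the matching members of $Y^{i-1}_\ell$ in nondecreasing order of $G_\ell$, and mark the first $N_\ell-1$ of them, or all of them if there are fewer. Let $Y_\ell^i$ consist of the members of $Y^{i-1}_\ell$ that are marked in no list. Then $|Y^{i-1}_\ell\setminus Y^i_\ell|<\kappa^{3W}\eta|Y_\ell|=|Y_\ell|/(2M)$. Since $c<M$, item \ref{clean:half} follows.

For \ref{clean:box}, let $\alpha'=\alpha_i(a)$ and let $\gamma'$ be the legal position in the hypothesis. For each $\ell$, consider the pattern on $\alpha'$ that $y^\ell$ matches. Since $y^\ell$ is unmarked, it is at place $N_\ell$ or later in the list of this pattern. Let $Y'_\ell$ consist of the first $N_\ell$ members of the list. We claim that
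\[ A_i(a)\times Y'_1\times\cdots\times Y'_m\subseteq Q^{i-1}, \]
with $\alpha'$ and $\gamma'$, is a box for $u_i$. We have checked \ref{B:spread}, and \ref{B:dense} holds because $N_\ell\geq\eta|Y_\ell|$. Every point of the product realizes $\gamma'$ and lies in the region of $v$. Moreover, $H\leq H(a)$ on $A_i(a)$, and $G_\ell\leq G_\ell(y^\ell)$ on $Y'_\ell$. By \eqref{eq:separable}, every point of the product violates $I_{u_i}$. This proves \ref{B:region}.

All the searches range over $\mathcal A$, over $\mathcal Y$, or over $q^{O(W)}$ partial selectors and patterns. Products are stored factor by factor, and $m\leq q$. The time bound follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lifting}]
The procedure walks through the nodes of $\Pi$. When it is at $v$, it holds a box for each node on the path from the root to $v$, together with the objects that Lemma \ref{lem:clean} provides for this box. It maintains the following invariant:
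\begin{itemize}
\item[$(*)$] if a node of the path is the $i$th child of its parent, then its box is included in the set $Q^{i-1}$ of the parent.
\end{itemize}
It starts at the root, with the box $\mathcal A\times\mathcal Y^m$, the empty core and the empty position.

Suppose it is at $v$, whose box has core $\alpha$ and position $\gamma$. Let $Q^c=A^c\times Y_1^c\times\cdots\times Y_m^c$ be the last set given by Lemma \ref{lem:clean} for this box. By item \ref{clean:half} of that lemma, $A^c$ is $2$-spread with core $\alpha$, and by \eqref{eq:W},
\[ \frac{|Y^c_\ell|}{|\mathcal Y|}\geq\frac{\eta^h}{2}\geq\kappa^{-W-3hW-1}\geq\kappa^{-5hW}. \]
Find by exhaustive search a selector $a\in A^c$ with the property in Lemma \ref{lem:range}.

We attach a set of at most $W$ blocks to each premise of $v$. To a clause $C$ we attach $\supp(C)$. Now let the premise be $I_u$, where $u$ is the $i$th child of a node $w$. Since $u$ is available at $v$, either $w=v$, or $w$ is an ancestor of $v$ and the path to $v$ passes through a later child of $w$. In both cases, using $(*)$ in the second, the set $Q^c$ of $v$ is included in the set $Q^i$ of $w$. In particular, the partial selector $\alpha_i(a)$ of $w$ is defined. We attach its domain to $I_u$.

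Let $J$ be the union of $\dom(\alpha)$ and the attached sets, so that $|J|\leq3W$ and $|J\setminus\dom(\alpha)|\leq2W$. Issue the request $(\gamma,J)$, and suppose that an answer $\gamma^+$ is received. By the choice of $a$, for each $\ell$ we can find $y^\ell\in Y^c_\ell$ such that $y^\ell_{b,a_b}$ is the $\ell$th field of $\gamma^+(b)$ for all $b\in J\setminus\dom(\alpha)$. By \ref{B:region}, the point $(a,y^1,\ldots,y^m)$ realizes $\gamma^+$ and lies in the region of $v$. It therefore violates a premise of $v$. By \ref{P:sound}, this premise is not a clause.

So the point violates a premise $I_u$, with $w$ and $i$ as above. By \ref{P:closed}, the restriction of $\gamma^+$ to $\dom(\alpha_i(a))$ is legal. Lemma \ref{lem:clean}\ref{clean:box}, applied at $w$, gives a box for $u$ inside the set $Q^{i-1}$ of $w$. Keep the boxes of $w$ and its ancestors, add the new box, and move to $u$. The invariant $(*)$ still holds.

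Every answer thus leads to a node that comes earlier in postorder, where a new request is issued. This can happen at most $M-1$ times. Each step takes time polynomial in $q^{hW}$ and the size of $\Pi$.
\end{proof}

\section{The Refutation Statement as a Lifted Formula}\label{sec:embedding}
Let $s$ be large for $F$, and let $t$ be the largest power of two with $t^{62}\leq s$. Then $t\geq n^2r$, and the choice of $s_0$ lets us assume that $t$ exceeds any given absolute constant. Put $\kappa=t^{29}$ and $q=t^{58}$.

In this section we assume that there is an integer $k\geq0$ such that
\begin{equation}\label{eq:normal}
\begin{gathered}
\text{all variables of $C_1$ are among } x_1,\ldots,x_k,\\
2^k\leq2r,\qquad n-k=2G\ \text{ for an integer } G\geq1.
\end{gathered}
\end{equation}
The general case is reduced to this one in Section \ref{sec:main}. We construct a presentation of $\REF(F,s)$.

\subsection{The Lines}
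The blocks are the triples $(\pi,g,j)\in\{0,1\}^k\times[G]\times[t]$. Their number satisfies $t\leq B\leq nrt\leq t^2$. We divide the $s$ lines into four kinds.
\begin{itemize}
\item \emph{Spare lines.} For each $j\in[r]$ and each literal $l$ such that $C_j\cup\{l\}$ is non-tautological, there is an initial line with this clause and with label $j$.
\item \emph{Block lines.} Each block $(\pi,g,j)$ has $q$ copies. Each copy has \emph{in-lines} $\lin(i,c)$ for $i\in[t]$ and $c\in\{0,1\}$. If $g<G$, it also has \emph{out-lines} $\lout(j')$ for $j'\in[t]$.
\item \emph{Top lines.} For each binary string $\sigma$ of length at most $k$, there is a derived line with clause $\cl\sigma$ and pivot $x_{|\sigma|+1}$. If $|\sigma|<k$, its left and right premises are the top lines of $\sigma0$ and $\sigma1$.
\item \emph{Padding.} All remaining lines are initial, with clause $C_1$ and label $1$.
\end{itemize}
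The first three kinds take at most $2nr+3tBq+2^{k+1}\leq t^{62}\leq s$ lines. We list the padding first, then the spare lines, then the copies of blocks in order of decreasing $g$, and finally the top lines in order of decreasing $|\sigma|$. Within a copy, the out-lines precede the in-lines. Thus line $s$ is empty, and all pointers defined here and below lead to earlier lines.

Given a point $(a,y^1,\ldots,y^m)$, we call copy number $a_b$ of a block $b$ its \emph{selected} copy. The selector alone determines the following data.
\begin{enumerate}[(S1)]
\item\label{S:selected} In the selected copy of $(\pi,g,j)$, all lines are derived. The pivot is $x_{k+2g}$ for in-lines and $x_{k+2g+1}$ for out-lines. The literals of these lines on $x_1,\ldots,x_k$ are those of $\cl\pi$.
\item\label{S:unselected} In every other copy, all lines are initial with label $1$. Their literals on $x_1,\ldots,x_k$ are those of $C_1$.
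\item In every copy of $(\pi,g,j)$ with $g<G$, the left and right pointers of $\lout(j')$ lead to $\lin(j,0)$ and $\lin(j,1)$ in the selected copy of $(\pi,g+1,j')$.
\item For $\pi\in\{0,1\}^k$, the left and right pointers of the top line of $\pi$ lead to $\lin(1,0)$ and $\lin(1,1)$ in the selected copy of $(\pi,1,1)$.
\end{enumerate}
The remaining data of copy number $i$ of a block $b$, whether selected or not, are read from the record $(y^1_{b,i},\ldots,y^m_{b,i})$. Its fields are as follows.
\begin{enumerate}[(T1)]
\item For each line of the copy and each variable $x$ among $x_{k+1},\ldots,x_n$, one field says whether the line contains $x$, $\neg x$, or neither.
\item For each in-line, two fields give its two pointers. Each leads to a spare line or to an out-line of the same copy.
\end{enumerate}
There are $m\leq3tn+4t\leq7t^2$ fields, each with at most $t+2nr\leq3t$ meaningful values. We take $2^d=4t$ and read every unused bit string as one fixed meaningful value. The fields for out-lines are ignored when $g=G$.

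This describes all the lines, and so it defines the map $z$. Each variable of $\REF(F,s)$ is constant, or is determined by the selector, or is determined by one entry of one table. So \ref{P:owner} holds. Condition \eqref{eq:kappa} holds too, since $(40\,mB^22^d)^4\leq1120^4\,t^{28}\leq t^{29}$.

\subsection{The Legal Positions}
As in \cite{AM} and \cite{dRGNPRS}, a legal position imitates a small part of the tree-like refutation that branches on all $n$ variables.

A \emph{placement} is an injective partial function $\lambda$ from blocks to binary strings such that $\lambda(\pi,g,j)$, when defined, has length $k+2g-2$ and begins with $\pi$, and such that $\lambda(\pi,1,1)=\pi$ for every $\pi$. A block outside $\dom(\lambda)$ is \emph{idle}.

Suppose that $\lambda(\pi,g,j)=\sigma$. The \emph{neighbours} of $\sigma$ are its prefix of length $|\sigma|-2$, if $g>1$, and its four extensions $\sigma cc'$ by two bits, if $g<G$. The block is \emph{complete} if all the neighbours are in the range of $\lambda$. In that case its \emph{parent index} is the third coordinate of the block mapped to the prefix, or $1$ if $g=1$. If $g<G$, its four distinct \emph{child indices} $j_{cc'}$ are defined by $\lambda(\pi,g+1,j_{cc'})=\sigma cc'$.

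We define the record of an idle or complete block $(\pi,g,j)$. Let $\omega=\pi0^{n-k}$, and let $\omega^c$ be $\omega$ with its bit number $k+2g-1$ set to $c$.
\begin{enumerate}[(R1)]
\item\label{R:active} If the block is complete, with string $\sigma$ and parent index $i$, then $\lin(i,c)$ has the clause $\cl{\sigma c}$. If moreover $g<G$, then $\lout(j_{cc'})$ has the clause $\cl{\sigma cc'}$, and the left and right pointers of $\lin(i,c)$ lead to $\lout(j_{c0})$ and $\lout(j_{c1})$.
\item\label{R:default} Every other in-line $\lin(i',c)$ has the clause $\cl{\omega^c}$, and every other out-line has the clause $\cl\omega$.
\item\label{R:spare} Consider an in-line whose pointers are not given by \ref{R:active}, and let $x=x_{k+2g}$. Its clause mentions every variable except possibly $x$. For $e\in\{0,1\}$, let $\tau^e$ be the assignment that gives $x$ the value $e$ and falsifies all literals of this clause on the other variables. Let $C^e$ be the first clause of $F$ falsified by $\tau^e$. The left and right pointers lead to the spare lines $C^0\cup\{x\}$ and $C^1\cup\{\neg x\}$.
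\end{enumerate}
The clauses in \ref{R:active} and \ref{R:default} agree with \ref{S:selected} on $x_1,\ldots,x_k$. The spare lines in \ref{R:spare} exist, because $\neg x\notin C^0$ and $x\notin C^1$. The record is undefined if some $C^e$ does not exist. In that case $\tau^e$ satisfies $F$.

A position $\gamma$ is \emph{legal} if there is a placement under which every block $b\in\dom(\gamma)$ is idle or complete and has the record $\gamma(b)$. Condition \ref{P:closed} is immediate.

Finally, let $C$ be one of the clauses \eqref{c:ax}--\eqref{c:last} for a line $u$. Put
\[
\supp(C)=\begin{cases}
\{b\} & \text{if $u$ is an in-line in a copy of $b$},\\
\{(\pi,g,j),(\pi,g+1,j')\} & \text{if $u$ is $\lout(j')$ in a copy of $(\pi,g,j)$},\\
\{(\pi,1,1)\} & \text{if $u$ is the top line of $\pi\in\{0,1\}^k$}.
\end{cases}
\]
In all other cases, and for all other clauses of $\REF(F,s)$, put $\supp(C)=\emptyset$.

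\begin{lemma}\label{lem:presentation}
These data form an explicit presentation of $\REF(F,s)$.
\end{lemma}

\begin{proof}
Explicitness is clear, as $s<(2t)^{62}$. It remains to prove \ref{P:sound}. Only the clauses \eqref{c:ax}--\eqref{c:last} can fail at a point. Let $C$ be such a clause for a line $u$, and let a point realize a legal position, with placement $\lambda$, whose domain includes $\supp(C)$. We show that $u$ is correct.

The padding, the spare lines and the top lines with $|\sigma|<k$ are always correct. By \ref{S:unselected}, so are the lines of unselected copies. Three cases remain.

Case 1: $u$ is the top line of $\pi\in\{0,1\}^k$. The block $(\pi,1,1)$ is never idle, so it is complete, with string $\pi$ and parent index $1$. The premises of $u$ are therefore $\cl{\pi0}$ and $\cl{\pi1}$, and the pivot is $x_{k+1}$, as required.

Case 2: $u$ is an in-line of a selected copy. If its pointers are given by \ref{R:active}, then it is $\cl{\sigma c}$, with premises $\cl{\sigma c0}$ and $\cl{\sigma c1}$. The pivot is right because $|\sigma c|+1=k+2g$. If its pointers are given by \ref{R:spare}, then the premises contain the required literals of the pivot. Their other literals are falsified by $\tau^0$ or $\tau^1$, and so belong to $u$.

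Case 3: $u$ is $\lout(j')$ in the selected copy of $b=(\pi,g,j)$. Let $b'=(\pi,g+1,j')$. Each of $b$ and $b'$ is idle or complete. Since $\lambda$ is injective, the following are equivalent:
\begin{itemize}
\item $b$ is complete and $j'$ is one of its child indices;
\item $\lambda(b)$ and $\lambda(b')$ are defined, and the first is a prefix of the second;
\item $b'$ is complete and its parent index is $j$.
\end{itemize}
If they hold, let $\sigma'=\lambda(b')$. Then $u$ is $\cl{\sigma'}$, its premises are $\cl{\sigma'0}$ and $\cl{\sigma'1}$, and its pivot has index $k+2g+1=|\sigma'|+1$. If they fail, then \ref{R:default} applies in both blocks. The line $u$ is $\cl\omega$, and its premises are the clauses of the two strings obtained from $\omega$ by setting bit number $k+2(g+1)-1$ to $0$ and to $1$. This is the index of the pivot. In both cases $u$ is correct.
\end{proof}

\begin{lemma}\label{lem:answer}
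There is an algorithm, running in time polynomial in $t$, that on any request of size at most $3t/20$ returns either an answer or a satisfying assignment of $F$.
\end{lemma}

\begin{proof}
Let $(\gamma,J)$ be the request. A block of $\dom(\gamma)$ is complete exactly when its record has an in-line with fewer than $n$ literals. Its string, parent index and child indices can then be read from the record. So we can compute the placement $\lambda$ that witnesses the legality of $\gamma$ and is defined only on the blocks $(\pi,1,1)$, the complete blocks of $\dom(\gamma)$, and the blocks mapped to their neighbours.

Go through the blocks of $J\cap\dom(\lambda)$. Whenever a neighbour of the string of such a block is missing from the range of $\lambda$, assign it to a block outside $J\cup\dom(\lambda)$ with the appropriate first two coordinates. This is possible because, for fixed $\pi$ and $g$, at most $6|J|+1<t$ blocks $(\pi,g,j)$ ever belong to $J\cup\dom(\lambda)$.

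Afterwards every block of $J$ is idle or complete, and the records of the blocks in $\dom(\gamma)$ are unchanged. Compute the records of the other blocks of $J$. If all are defined, we have an answer. Otherwise \ref{R:spare} has produced a satisfying assignment.
\end{proof}

\section{The Lower Bounds and the Extraction Algorithm}\label{sec:main}
The three theorems of the Introduction follow from one statement. We keep the meaning of $t$ and $\kappa$ from Section \ref{sec:embedding}.

\begin{theorem}\label{thm:general}
Let $s$ be large for $F$. Let $\Pi$ be a nested refutation of $\REF(F,s)$ with $M$ nodes and depth at most $h$, where $h\geq1$ is an integer and $h\log(2M)\leq4t$. Then $F$ is satisfiable, and a satisfying assignment can be computed deterministically in time polynomial in $(Ms)^{h^2}$ and the size of $\Pi$.
\end{theorem}

\begin{proof}
Renumber the clauses and variables of $F$ so that $C_1$ is a shortest clause and its variables are $x_1,\ldots,x_{k_0}$. This only renames the variables of $\REF(F,s)$.

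If $2^{k_0}>r$, a random assignment falsifies fewer than one clause in expectation, and the method of conditional expectations finds a satisfying assignment.

If $2^{k_0}\leq r$ and $n\leq k_0+1$, try all $2^n\leq2r$ assignments. One of them satisfies $F$. Otherwise branching on all variables would give a resolution refutation of $F$ with fewer than $4r$ lines, which could be padded to a satisfying assignment of $\REF(F,s)$. This is impossible, since nested refutations are sound: given any assignment, start at the root and repeatedly pass to a violated premise; the assignment stays in the region of the current node, the node moves backwards in postorder, and so a violated clause is reached.

In the remaining case, \eqref{eq:normal} holds for the value $k\in\{k_0,k_0+1\}$ that has the parity of $n$. Take the presentation of Lemma \ref{lem:presentation} and let
\[ W=\lceil h\log_\kappa(2M)\rceil+1. \]
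Then $2\leq W\leq4t/(29\log t)+2\leq t/20$. Since $h\leq4t$, we also have $hW\leq t^2\leq B^2$. So \eqref{eq:W} holds. Run the procedure of Theorem \ref{thm:lifting} and pass its requests, which have size at most $3t/20$, to the algorithm of Lemma \ref{lem:answer}. Some request is not answered, and on it the algorithm returns a satisfying assignment of $F$. The time bound follows from $q^{W}\leq\kappa^4(2M)^{2h}$ and $\kappa\leq s$.
\end{proof}

We record when the hypothesis is met. By Proposition \ref{prop:nested}(i), a semantic Cutting Planes refutation of length at most $2^t$ gives $h=1$ and $\log(2M)\leq t+2$. The formula $\REF(F,s)$ has $t^{O(1)}$ clauses. So by Proposition \ref{prop:nested}(ii), a Stabbing Planes refutation of length at most $2^{\sqrt t}$ gives
\[ h\log(2M)\leq(\sqrt t+1)\bigl(2\sqrt t+O(\log t)\bigr)\leq4t. \]
Call refutations within these two length bounds \emph{short}.

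\begin{proof}[Proof of Theorem \ref{thm:lower}]
If $F$ is unsatisfiable, Theorem \ref{thm:general} excludes short refutations. Since $t>s^{1/62}/2$ and $s\geq s_0$, we have $t\geq s^{1/63}$ and $\sqrt t\geq s^{1/125}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:extract}]
If $\Pi$ is short, apply Theorem \ref{thm:general} with $h=1$. Otherwise the size of $\Pi$ exceeds $2^t\geq2^n$, and there is time to try all assignments.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:SP}]
If $\Pi$ is not short, its size exceeds $2^{\sqrt t}\geq2^n$, and we try all assignments. If it is short, we answer that $F$ is satisfiable, which is correct by Theorem \ref{thm:general}. In this case $h$ is logarithmic and $M$ is polynomial in $s$ and the size of $\Pi$, so the same theorem finds an assignment in quasipolynomial time.
\end{proof}

\begin{remark}\label{rem:encodings}
Both proof systems are closed under substituting constants and literals for variables. So the theorems hold for every encoding of the refutation statement that, after an efficiently computable substitution of this kind, consists of true clauses and weakenings of clauses of $\REF(F,s)$. This covers the relativized statement of \cite{AM}: switch all lines on.
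\end{remark}

\begin{remark}
In \ref{S:unselected} we use that $\REF(F,s)$ allows an initial line to carry premise pointers. This lets the selector disable a line without overwriting the pointers stored in the tables. We make no claim about encodings that forbid such pointers and also have no variables for switching lines off.
\end{remark}

\begin{thebibliography}{99}

\bibitem{PAP}
Noel Arteche, Albert Atserias, Susanna F. de Rezende, and Erfan Khaniki.
\newblock The proof analysis problem.
\newblock arXiv:2506.16956, 2025.

\bibitem{PAPFrege}
Noel Arteche, Susanna F. de Rezende, Erfan Khaniki, and Kilian Risse.
\newblock The proof analysis problem for constant-depth Frege.
\newblock arXiv:2611.08305, 2026.

\bibitem{AM}
Albert Atserias and Moritz M\"uller.
\newblock Automating resolution is NP-hard.
\newblock {\em Journal of the ACM}, 67(5), 2020. The formula is taken from arXiv:1904.02991v1.

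\bibitem{SP}
Paul Beame, Noah Fleming, Russell Impagliazzo, Antonina Kolokolova, Denis Pankratov, Toniann Pitassi, and Robert Robere.
\newblock Stabbing planes.
\newblock In {\em Proc. 9th ITCS}, 2018.

\bibitem{CCT}
William Cook, Collette R. Coullard, and Gy\"orgy Tur\'an.
\newblock On the complexity of cutting-plane proofs.
\newblock {\em Discrete Applied Mathematics}, 18(1):25--38, 1987.

\bibitem{dRGNPRS}
Susanna F. de Rezende, Mika G\"o\"os, Jakob Nordstr\"om, Toniann Pitassi, Robert Robere, and Dmitry Sokolov.
\newblock Automating algebraic proof systems is NP-hard.
\newblock In {\em Proc. 53rd STOC}, 2021.

\bibitem{FGIPRTW}
Noah Fleming, Mika G\"o\"os, Russell Impagliazzo, Toniann Pitassi, Robert Robere, Li-Yang Tan, and Avi Wigderson.
\newblock On the power and limitations of branch and cut.
\newblock In {\em Proc. 36th CCC}, 2021.

\bibitem{GGKS}
Ankit Garg, Mika G\"o\"os, Pritish Kamath, and Dmitry Sokolov.
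\newblock Monotone circuit lower bounds from resolution.
\newblock In {\em Proc. 50th STOC}, 2018.

\bibitem{Garlik}
Michal Garl\'{\i}k.
\newblock Resolution lower bounds for refutation statements.
\newblock In {\em Proc. 44th MFCS}, 2019.

\bibitem{GP}
Max Gl\"aser and Marc E. Pfetsch.
\newblock Sub-exponential lower bounds for branch-and-bound with general disjunctions via interpolation.
\newblock In {\em Proc. 35th SODA}, 2024.

\bibitem{GKMP}
Mika G\"o\"os, Sajin Koroth, Ian Mertz, and Toniann Pitassi.
\newblock Automating cutting planes is NP-hard.
\newblock In {\em Proc. 52nd STOC}, 2020. arXiv:2004.08037.

\bibitem{GPW}
Mika G\"o\"os, Toniann Pitassi, and Thomas Watson.
\newblock Query-to-communication lifting for BPP.
\newblock In {\em Proc. 58th FOCS}, 2017.

\bibitem{OD}
Ryan O'Donnell.
\newblock {\em Analysis of Boolean Functions}.
\newblock Cambridge University Press, 2014.

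\bibitem{Pudlak}
Pavel Pudl\'ak.
\newblock On reducibility and symmetry of disjoint NP pairs.
\newblock {\em Theoretical Computer Science}, 295:323--339, 2003.

\bibitem{WPHP}
{\em Resolution lower bounds versus the weak pigeonhole principle}.
\newblock Preprint, arXiv:2612.22676, 2026.

\end{thebibliography}
\end{document}
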